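\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sy}{\mathbb S}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\op}{_{\mathrm{op}}}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\dirac}{\boldsymbol\delta}
\newcommand{\PP}{\mathscr P}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\DD}{\mathscr D}
\newcommand{\LL}{\mathsf L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}

\title{Bootstrap Approximation of Every Order for the Operator Norm:\\ A Schur Complement Approach}
\author{Claude}
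\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\widehat\Sigma$ be the sample covariance operator of $n$ i.i.d.\ observations in a separable Hilbert space, and let $T_n=\sqrt n\|\widehat\Sigma-\Sigma\|\op$. Under the eigenvalue decay $\lambda_l(\Sigma)\asymp l^{-2\beta}$, Lopes showed that the bootstrap approximates the law of $T_n$ at the rate $n^{-\frac{\beta-1/2}{2\beta+4+\epsilon}}$ in the Kolmogorov metric. We show that resampling attains every polynomial rate in this problem. After $j\geq0$ rounds of prepivoting, the Kolmogorov error of the non-parametric bootstrap is $O(n^{-j-1/2}\sqrt{\log n})$, and the resulting confidence balls have coverage error $O(n^{-j-1})$, uniformly over the nominal level. In particular, the ordinary bootstrap has coverage error $O(1/n)$. The distribution function of $T_n$ also has an expansion in powers of $1/n$ to any order. We impose neither a decay profile nor Cram\'er's condition, and the data may lie on a lattice. The dimension must exceed a constant depending on the order, and we show that such a condition is necessary.
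\end{abstract}

\section{Introduction}

Consider a sample $X_1,\dots,X_n$ from a centered distribution $P$ on a real separable Hilbert space $\HH$. Write $\Sigma=\E(X_1\otimes X_1)$ and $\widehat\Sigma=\frac1n\sum_{i=1}^nX_i\otimes X_i$. Confidence regions for $\Sigma$, and simultaneous error bars for its eigenvalues, can be built from the distribution of
\[
T_n=\sqrt n\,\|\widehat\Sigma-\Sigma\|\op .
\]
This distribution has no tractable form, and so it is usually estimated by resampling.

Several papers have bounded the error of such estimates in the Kolmogorov metric. Up to logarithms, Han, Xu and Zhou \cite{HXZ} obtained the rate $p^{9/8}/n^{1/8}$ for $\HH=\R^p$. When $\lambda_l(\Sigma)\asymp l^{-2\beta}$ with $\beta>1/2$, Lopes, Erichson and Mahoney \cite{LEM} obtained the dimension-free rate $n^{-\frac{\beta-1/2}{6\beta+4}}$. The work closest to ours is that of Lopes \cite{Lopes}, who improved this to $n^{-\frac{\beta-1/2}{2\beta+4+\epsilon}}$ in general Hilbert spaces, and asked for rates that are not tied to a decay profile. Giessing \cite{Giessing} gave bounds in terms of the effective rank, based on a Gaussian approximation of order $n^{-1/6}$. A different resampling scheme, designed for large effective rank, is studied in \cite{ZJY}.

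All of these rates are slower than $n^{-1/2}$, but classical theory suggests that much more could be true. For symmetric intervals based on a smooth function of a finite-dimensional mean, the bootstrap has coverage error $O(1/n)$, and each bootstrap iteration gains another factor $1/n$ \cite{Hall,Beran,HM}. For high-dimensional maxima, near $n^{-1/2}$ rates are now available for general covariance matrices \cite{LM}, and Koike \cite{Koike} proved second-order accuracy of a double bootstrap for data with a Stein kernel. These results do not cover $T_n$. The operator norm is not differentiable where its extreme eigenvalues collide, the limit of $\sqrt n(\widehat\Sigma-\Sigma)$ has no density in infinite dimensions, and the model of \cite{Lopes} includes lattice data, for which Cram\'er's condition fails.

\medskip\noindent\textbf{Contributions.} We show that the higher-order theory nevertheless holds for $T_n$.
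\begin{enumerate}
\item After $j$ rounds of prepivoting, the bootstrap has Kolmogorov error $O(n^{-j-1/2}\sqrt{\log n})$ and coverage error $O(n^{-j-1})$. The case $j=0$ is the procedure studied in \cite{Lopes}.
\item The distribution function of $T_n$ has a uniform expansion in powers of $1/n$ to any order. In particular, Gaussian approximation holds at the rate $1/n$.
\item The exponents do not depend on the spectrum. We need finitely many moments and one half of the two-sided variance condition in \cite{Lopes}. The only added requirement is that the dimension exceed a constant depending on $j$, and this cannot be avoided.
\end{enumerate}

\noindent\textbf{Proof techniques.} The approach of \cite{Lopes} projects the data onto leading principal components, and the projection error limits the rate. We reduce the dimension exactly instead. With high probability, deleting a \emph{fixed} number of rows and columns lowers the norm of $\sqrt n(\widehat\Sigma-\Sigma)$ by a definite amount. The event $\{T_n\leq t\}$ then says that two Schur complements of fixed size are positive semidefinite. These matrices are smooth functions of the data, even at eigenvalue collisions.

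The second step is to show that the nonlinearity of the Schur complements can replace Cram\'er's condition. The principle that non-degenerate higher derivatives can play this role, by way of Weyl differencing, is due to G\"otze \cite{G79,G89}, who treated smooth scalar functionals; see also \cite{BG} for quadratic forms. Here the $k$th derivative is a sum over walks of length $k$, and we prove that it is highly non-degenerate by constructing many cycles that do not interact. The argument applies to empirical distributions and to data-dependent thresholds, which is what allows it to be iterated.

These steps lose small powers of $n$. We recover them at the end by comparing expansions at different sample sizes, in the manner of Richardson extrapolation.

\medskip\noindent\textbf{Notation and terminology.} Let $\Sy$ be the space of self-adjoint Hilbert--Schmidt operators on $\HH$, with inner product $\langle A,B\rangle_F=\tr(AB)$ and norm $\|\cdot\|_F$. The eigenvalues of $\Sigma$ are $\lambda_1\geq\lambda_2\geq\cdots$, with orthonormal eigenvectors $\phi_1,\phi_2,\dots$, and $\Pi_m$ is the projection onto the span of $\phi_1,\dots,\phi_m$. We put $Y_i=X_i\otimes X_i$, and $\dirac_x$ is the point mass at $x$.

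The symbols $\P_Q$ and $\E_Q$ refer to a sample from a distribution $Q$, which need not be centered. Its empirical distribution is $Q_n$ (or $P_n$, when $Q=P$). In this case we put
\[
\Sigma_Q=\E_QY_1,\qquad S_n=\sqrt n(\Sigma_{Q_n}-\Sigma_Q),\qquad T_n=\|S_n\|\op.
\]
The covariance operator of $Y_1\in\Sy$ under $Q$ is $\Gamma_Q$. Lastly, $G_Q$ is a centered Gaussian element of $\Sy$ with covariance $\Gamma_Q$, and $\Phi_Q(t)=\P(\|G_Q\|\op\leq t)$.

\section{Main result}

Our bounds are non-asymptotic. They depend on $P$ and $\HH$ only through the parameters of the next assumption, and so they apply to triangular arrays.

\begin{assumption}[Model with parameters $d$ and $\kappa$]\label{A}
The observations are centered and i.i.d., with $\dim(\HH)\geq d$ and $\lambda_d>0$. In addition:
\begin{enumerate}[(a)]
\item $(\E\|X_1\|^{2d})^{1/d}\leq\kappa\lambda_d$.
\item $\var\langle X_1,AX_1\rangle\geq\kappa^{-1}\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2$ for all $A\in\Sy$.
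\end{enumerate}
\end{assumption}

\noindent\textbf{Remarks.} Both conditions are scale invariant. If the moments of $\|X_1\|$ up to order $2d$ are comparable, then (a) only bounds $\tr(\Sigma)/\lambda_d$, which is a variant of the effective rank. Condition (b) is the lower bound in Assumption 2.1(c) of \cite{Lopes}.

\medskip
We next recall prepivoting \cite{Beran}, which replaces a statistic by the value of its bootstrap distribution function at that statistic. Start with $\rho_0(t,Q)=t$, and for $j\geq0$ define
\begin{equation}\label{eq:prepivot}
T_{n,j}=\rho_j(T_n,Q_n),\qquad H_j(u,Q)=\P_Q(T_{n,j}\leq u),\qquad \rho_{j+1}(t,Q)=H_j(\rho_j(t,Q),Q).
\end{equation}
The dependence of $H_j$ and $\rho_j$ on $n$ is suppressed. Thus $T_{n,0}=T_n$. If $T^*_{n,j}$ is the version of $T_{n,j}$ obtained by sampling with replacement from the data, then $\P(T_{n,j}^*\leq t\,|X)=H_j(t,P_n)$. In particular, $T_{n,0}^*=\sqrt n\|\widehat\Sigma^*-\widehat\Sigma\|\op$. Bootstrapping $T_{n,j}$ gives the level $u$ confidence region
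\[
\mathcal B_j(u)=\big\{A\in\Sy:\ \rho_{j+1}\big(\sqrt n\|\widehat\Sigma-A\|\op,P_n\big)\leq u\big\}.
\]
Each $\rho_j$ is non-decreasing in $t$, and so this is an operator norm ball centered at $\widehat\Sigma$.

\begin{theorem}\label{thm}
For every integer $j\geq0$, there are constants $d$ and $c$ depending only on $j$ such that the following hold for all $n\geq2$, whenever Assumption~\ref{A} holds with parameters $d$ and $\kappa$.
\begin{enumerate}[(i)]
\item With probability at least $1-c/n$,
\[
\sup_{t\in\R}\big|\P(T_{n,j}\leq t)-\P(T^*_{n,j}\leq t\,|X)\big|\ \leq\ c\sqrt{\log n}\,\Big(\frac{\kappa^d}{n}\Big)^{j+1/2}.
\]
\item The coverage error satisfies
\[
\sup_{0\leq u\leq1}\big|\P(\Sigma\in\mathcal B_j(u))-u\big|\ \leq\ c\,\Big(\frac{\kappa^d}{n}\Big)^{j+1}.
\]
\item There are functions $a_1,\dots,a_j$, depending on $P$ but not on $n$, with $|a_l|\leq c\kappa^{dl}$ and
\[
\sup_{t\in\R}\Big|\P(T_n\leq t)-\Phi_P(t)-\sum_{l=1}^j\frac{a_l(t)}{n^l}\Big|\ \leq\ c\,\Big(\frac{\kappa^d}{n}\Big)^{j+1}.
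\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks.} In the model of \cite{Lopes}, the parameter $\kappa$ is bounded as soon as $\dim(\HH)\geq d$, for every $\beta>1/2$. Part (i) with $j=0$ then bounds the same distance as Theorem 2.1 of that paper, at the rate $\sqrt{\log(n)/n}$. (When $\dim(\HH)<d$, Sections 6 and 7 of \cite{Lopes} already give $n^{-1/2}$ up to logarithms, since no projection is needed.) Every other case of Theorem~\ref{thm} is faster than $n^{-1/2}$. For example, the double bootstrap has Kolmogorov error $O(n^{-3/2}\sqrt{\log n})$ and coverage error $O(n^{-2})$. The theorem also allows the effective rank to grow like a small power of $n$.

The coverage rates are those known for symmetric intervals in the smooth function model \cite{HM}. We do not prove matching lower bounds for a fixed $j$. Also, the value of $d$ given by the proof is very large, and Monte Carlo error is not considered.

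\section{Examples of conforming and non-conforming models}

Let $\zeta_l=\langle X_1,\phi_l\rangle/\sqrt{\lambda_l}$. The model of \cite{Lopes} requires $\lambda_l\asymp l^{-2\beta}$ with $\beta>1/2$, polynomial growth of $\sup_l\|\zeta_l\|_{L^q}$ in $q$, and $\var(\sum_{i,l}B_{il}\zeta_i\zeta_l)\asymp\|B\|_F^2$ for all finite symmetric matrices $B$.

\begin{proposition}\label{prop:conform}
For every integer $d\leq\dim(\HH)$, this model satisfies Assumption~\ref{A}, with $\kappa$ depending only on $d$ and the constants of the model.
\end{proposition}
\begin{proof}
Condition (a) follows from $(\E\|X_1\|^{2d})^{1/d}\leq\sum_l\lambda_l\|\zeta_l\|_{L^{2d}}^2$. If $A=\Pi_mA\Pi_m$ for some $m$, then (b) follows by taking $B=\Sigma^{1/2}A\Sigma^{1/2}$. The general case follows by continuity.
\end{proof}

\noindent\textbf{Remarks.} The same proof covers arbitrary summable spectra with $\lambda_d>0$ when the scores are i.i.d.\ with $\E\zeta_1^{2d}<\infty$ and $\var(\zeta_1^2)>0$, because then
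\[
\var\Big(\sum_{i,l}B_{il}\zeta_i\zeta_l\Big)=2\sum_{i\neq l}B_{il}^2+\var(\zeta_1^2)\sum_lB_{ll}^2.
\]
Conditioning on the scale shows that (b) also holds for scale mixtures of Gaussian distributions. In infinite dimensions, non-trivial mixtures of this kind are excluded in \cite{Lopes}.

\begin{proposition}
Any value of $d$ for which Theorem~\ref{thm}(ii) holds must satisfy $3^d\geq j+1$. If condition (b) is dropped, then Theorem~\ref{thm}(iii) fails for $j=0$, even when $\dim(\HH)=\infty$ and the data are bounded.
\end{proposition}
\begin{proof}
Let $X_1$ be uniform on $\{-1,0,1\}^d$, which satisfies Assumption~\ref{A} by the previous remarks. Then $P_n$ takes at most $(n+1)^{3^d}$ values, and so $T_{n,j+1}$ has an atom of mass at least $(n+1)^{-3^d}$. The left side of (ii) is at least half of this mass.

Next, let $X_1=\pm\phi_l$, each sign having probability $2^{-l-1}$, for $l\geq1$. Condition (a) holds for every $d$, with $\kappa=2^d$. The operators $S_n$ and $G_P$ are diagonal, and $\mathrm{diag}(2,-1,-1,0,\dots)$ lies in the support of $G_P$. By the central limit theorem, $S_n$ is within distance $1/4$ of this point with probability bounded away from zero for large $n$. On that event, $T_n$ equals the first diagonal entry of $S_n$, which takes $O(\sqrt n)$ values. Hence $T_n$ has an atom of mass at least of order $n^{-1/2}$, whereas $\|G_P\|\op$ has no atoms.
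\end{proof}

\section{Outline of the proof of Theorem~\ref{thm}}\label{sec:outline}

\noindent\textbf{Special indices and constants.} Rescale the data so that $\tr(\Sigma)=1$. Then $\lambda_d\geq1/\kappa$ and $\E\|X_1\|^{2d}\leq\kappa^d$. Fix $j$, and put
\[
J=2j+2,\qquad K=4J,\qquad N_0=\lceil c_0\kappa^d\rceil.
\]
All smoothing is done at the scale of an auxiliary integer $N\geq N_0$, and the sample size may be any $n\geq N$. The truncation level is $b=N^{1/\sqrt d}$. We take $d\geq9$, so that $\kappa^3\leq b$.

The letters $\eta,\gamma,\delta$ denote positive exponents. Each statement below is made for exponents that are small enough in terms of $j$, for $d$ large enough in terms of $j$ and the exponents, and for $c_0$ large enough in terms of all of these. In particular, $b$ may be assumed smaller than any prescribed power of $N$. The letter $C$ denotes constants that depend \emph{only on $j$}. The constants $c_r$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may also depend on $d$ and the exponents, but not on $N$, $n$, $\kappa$ or the distributions. We write $x\doteq y$ for $|x-y|\lesssim N^{-K}$. A quantity is \emph{negligible} if it is $O(N^{-L})$ for every fixed $L$.

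\medskip\noindent\textbf{Neighborhoods of $P$.} Let $\PP$ be the set of distributions on $\{x:\|x\|^2\leq b\}$. With $y=x\otimes x$, put $\Psi(x)=(y,y\otimes y)$, equipped with the Hilbert--Schmidt norm. Define the convex set
\[
\QQ(\eta)=\Big\{Q\in\PP:\ \Big\|\int\Psi\,d(Q-P)\Big\|\leq N^{-\eta}\Big\}.
\]
If $Q\in\QQ(\eta)$, then $\|\Sigma_Q-\Sigma\|_F\leq N^{-\eta}$ and $\|\Gamma_Q-\Gamma_P\|\op\leq4N^{-\eta}$. Therefore
\begin{equation}\label{eq:nd}
\langle A,\Gamma_QA\rangle_F+4N^{-\eta}\|A\|_F^2\ \geq\ \kappa^{-1}\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2\ \geq\ b^{-1}\|\Pi_dA\Pi_d\|_F^2.
\end{equation}
By Lemma~\ref{lem:tails}, the events $\|S_n\|_F\geq b^2$ and $\|G_Q\|_F\geq b^2$ have negligible probability for all $Q\in\PP$. So does the event $Q_n\notin\QQ(\eta)$ when $Q\in\QQ(2\eta)$. We use these facts without further comment.

\medskip\noindent\textbf{Smooth functions.} We consider functions on convex subsets of products of $\Sy$, $\PP$ and Euclidean spaces, where $\PP$ carries the total variation norm. Derivatives are taken within the domain. Derivatives in $Q$ act on signed measures of mass zero, and are required to do so by integration against bounded Borel kernels, as in the von Mises calculus. A function $g$ is \emph{$\eta$-smooth} if
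\[
\|D^rg\|\leq c_rN^{\eta(r+1)}\qquad\text{for all }r\geq0.
\]
By the chain rule, products and compositions of $\eta$-smooth functions are $C\eta$-smooth. So is a continuous solution $t(z)$ of an $\eta$-smooth equation $g(t,z)=0$, provided that $|t|\lesssim N^\eta$ and $\partial_tg\gtrsim N^{-\eta}$ along it. Throughout, $\chi:\R\to[0,1]$ is a fixed $C^\infty$ function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

\medskip\noindent\textbf{A decomposition for Theorem~\ref{thm}.} For a smooth data-dependent radius $R(Q_n)$, we will show that
\begin{equation}\label{eq:plan}
\P_Q\big(T_n\leq R(Q_n)\big)\ \doteq\ \E_Qf\big(S_n,R(Q_n)\big)\ \doteq\ \sum_{l=0}^Kn^{-l}\LL_lf^R(Q).
\end{equation}
Here $f$ is smooth, $f^R(A,Q')=f(A,R(Q'))$, and the $\LL_l$ are linear operators. The second relation is proved in Section~\ref{sec:exp}, and the first in Section~\ref{sec:smooth}. Section~\ref{sec:iter} applies \eqref{eq:plan} inductively to the radii of the balls $\mathcal B_j(u)$, and Section~\ref{sec:final} completes the proof.

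\section{Expansions for smooth functionals}\label{sec:exp}

\begin{proposition}\label{prop:exp}
There are linear operators $\LL_0,\dots,\LL_K$, not depending on $n$, with the following properties. Let $g(A,Q',z)$ be $\eta$-smooth in $A\in\Sy$, $Q'\in\PP$ and a Euclidean parameter $z$. Suppose that $g$ is even in $A$, and does not depend on $A$ when $\|A\|_F\geq2b^2$. Then, for $Q\in\PP$ and $r\geq0$,
\begin{align}
\Big|\E_Qg(S_n,Q_n,z)-\sum_{l=0}^Kn^{-l}\LL_lg(Q,z)\Big|&\ \lesssim\ N^{C\eta}n^{-K-1},\label{eq:exp}\\
\|D^r\LL_lg(Q,z)\|&\ \leq\ c_rN^{C\eta(r+1)}\,\P\big((G_Q,Q,z)\in\supp g\big).\label{eq:local}
\end{align}
Moreover, $\LL_0g(Q,z)=\E g(G_Q,Q,z)$, and $\LL_l1=0$ for $l\geq1$.
\end{proposition}

\begin{proof}
We use Bergstr\"om's method \cite{Bergstrom}; compare \cite{G81}. Suppress $z$, and define the commuting averaging operators
\[
\mathsf U_sg(A,Q')=\E_Qg\big(A+s(Y_1-\Sigma_Q),\,Q'+s^2(\dirac_{X_1}-Q)\big),\qquad \mathsf V_sg(A,Q')=\E g(A+sG_Q,Q').
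\]
We only apply at most $n$ of them, with $|s|\leq n^{-1/2}$, and evaluate at $(0,Q)$. Hence the second argument of $g$ always lies in $\PP$. Put $\mathsf D_s=\mathsf U_s-\mathsf V_s$.

The function $s\mapsto\mathsf D_sg$ and its first two derivatives vanish at $0$, because $Y_1-\Sigma_Q$ and $G_Q$ have the same mean and covariance, and $\dirac_{X_1}-Q$ has mean zero. Taylor's formula in each variable of $\mathsf D_{s_1}\cdots\mathsf D_{s_p}g$ therefore gives $|\mathsf D_s^pg|\lesssim N^{C\eta}|s|^{3p}$ for $p\leq L:=2K+2$.

For $s=n^{-1/2}$, we have $\E_Qg(S_n,Q_n)=\mathsf U_s^ng(0,Q)$, as well as the algebraic identity
\[
\mathsf U_s^n=\sum_{p<L}\binom np\mathsf D_s^p\mathsf V_s^{n-p}+\mathsf D_s^L\sum_{i=0}^{n-L}\binom{n-1-i}{L-1}\mathsf U_s^i\mathsf V_s^{n-L-i}.
\]
The coefficients in the second sum add up to $\binom nL$, so this part contributes $O(N^{C\eta}n^{-K-1})$. The $p$th term of the first sum contributes $\binom npu_p(n^{-1/2})$, where
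\[
u_p(s)=\E\,[\mathsf D_s^pg]\big(\sqrt{1-ps^2}\,G_Q,\,Q\big).
\]
This function does not depend on $n$, and it is $O(N^{C\eta}|s|^{3p})$. It is even, because $g$ is even and $G_Q$ is symmetric. Expand $u_p$ at $0$ with a remainder of order $s^{2(K+p+1)}$, and expand $\binom np$ as a polynomial in $n$. Collecting powers of $n$ gives \eqref{eq:exp}. The term $p=0$ gives $\LL_0$, and the others give only negative integer powers of $n$.

By construction, $\LL_lg(Q)$ is a fixed linear combination of terms $\E\,D^rg(G_Q,Q)[w_1,\dots,w_r]$ with $r\leq C$. Each direction $w_i$ is $G_Q$, or an independent copy of $G_Q$, or $Y_a-\Sigma_Q$, or $\dirac_{X_a}-Q$, for independent $X_a\sim Q$. A derivative in $Q$ acts on the second argument of $g$, on the law or centering of an $X_a$, or on the law of a Gaussian element. In the last case we use the Gaussian interpolation formula
\[
D_Q\,\E F(G_Q)[\mu]=\frac12\int\E\,D^2F(G_Q)[x\otimes x-\Sigma_Q,\,x\otimes x-\Sigma_Q]\,\mu(dx).
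\]
Thus each differentiation yields terms of the same type, with at most two more derivatives of $g$ and an extra factor $O(b^2)$. All the integrands vanish unless $(G_Q,Q,z)\in\supp g$. Those having $G_Q$ itself as a direction also vanish unless $\|G_Q\|_F\leq2b^2$. This proves \eqref{eq:local}.
\end{proof}

\section{Smoothing the indicator of a ball}\label{sec:smooth}

In this section, $\gamma$ is a given exponent and $\tau=N^{-\gamma}$. We put $\delta=C_1\gamma$, where $C_1\geq4$ is a sufficiently large constant depending only on $j$.

\begin{proposition}\label{prop:smooth}
There is a $C\gamma$-smooth function $f$ on $\Sy\times\R$, even in its first argument and not depending on $n$, with the following properties.
\begin{enumerate}[(a)]
\item If $\|A\|\op\geq t+\tau$ or $\|A\|_F\geq2b^2$, then $f(A,t)=0$. If $\|A\|\op\leq t-3\tau$ and $\|A\|_F\leq b^2$, then $f(A,t)=1$.
\item If $Q\in\QQ(\delta)$, and $R:\PP\to\R$ is $\gamma$-smooth or constant, then $\P_Q(T_n\leq R(Q_n))\doteq\E_Qf(S_n,R(Q_n))$.
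\end{enumerate}
\end{proposition}

\begin{proof}
Let $m=\lceil40(K+1)/\gamma\rceil$, let $\mathbb V$ be the range of $\Pi_m$, and put $A^\circ=(I-\Pi_m)A(I-\Pi_m)$. When $\|A^\circ\|\op<t$, let $Z_\pm$ equal $(t\mp A^\circ)^{-1}$ on $\mathbb V^\perp$ and $0$ on $\mathbb V$. Define the Schur complements
\begin{equation}\label{eq:schur}
M_\pm(A,t)=\Pi_m\big(t\mp A-AZ_\pm A\big)\Pi_m .
\end{equation}
We view $M=(M_+,M_-)$ as a point in the Euclidean space of pairs of symmetric $m\times m$ matrices, which has dimension $m'=m(m+1)$. Let $\mathcal C$ be the cone of positive semidefinite pairs. When $\|A^\circ\|\op<t$, we have $\|A\|\op\leq t$ if and only if $M(A,t)\in\mathcal C$.

Let $\nu$ be the smooth approximation to $\|\cdot\|\op$ in Lemma~\ref{lem:softmax}, and put
\[
\psi(A,t)=\chi\big(\|A\|_F^2/b^4\big)\,\Big(1-\chi\big((t-\nu(A^\circ))/\tau\big)\Big).
\]
This cutoff equals $1$ if $\|A\|_F\leq b^2$ and $t-\|A^\circ\|\op\geq3\tau$. It vanishes unless $\|A\|_F\leq\sqrt2b^2$ and $t-\|A^\circ\|\op\geq0.95\tau$. For a $\gamma$-smooth $R$, define a measure on $\R^{m'}$ by
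\[
\mu(\,\cdot\,)=\E_Q\Big[\psi(S_n,R(Q_n))\,1\{M(S_n,R(Q_n))\in\cdot\,\}\Big].
\]
It has mass at most $1$ and is supported in the ball of radius $N$. Lemma~\ref{lem:gap} below gives $\P_Q(T_n\leq R(Q_n))\doteq\mu(\mathcal C)$. With $L=(K+3)m'+K$, Lemma~\ref{lem:cf} shows that the Fourier transform satisfies
\begin{equation}\label{eq:cf}
|\widehat\mu(\theta)|\lesssim N^{-L}\qquad\text{for }N^\delta\leq|\theta|\leq N^{K+2}.
\end{equation}

Choose a radial $C^\infty$ function $\vartheta$, supported in the unit ball, with $\widehat\vartheta(\theta)=1+O(|\theta|^{L/\delta})$. A linear combination of dilates of one bump function will do. Let $\vartheta_h$ be its rescaling to bandwidth $h=N^{-2\delta}$, and define
\[
F=1_{\mathcal C}*\vartheta_h,\qquad f(A,t)=\psi(A,t)\,F(M(A,t)).
\]
Then $f$ is $C\gamma$-smooth. It is even, because replacing $A$ with $-A$ exchanges $M_+$ and $M_-$. If $f(A,t)\neq0$, then $M_\pm\succeq-hI$, which forces $\|A\|\op\leq t+h$. If $\|A\|\op\leq t-h$, then $M_\pm\succeq hI$ and $F(M)=1$. This proves (a). It also proves (b) for constants $R$ with $|R|>N^\gamma$, and all other constants are $\gamma$-smooth.

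It remains to show that $\mu(\mathcal C)\doteq\int F\,d\mu$. Take a Schwartz probability density whose Fourier transform is supported in the unit ball, rescale it to bandwidth $N^{-K-2}$, and let $\mu'$ be its convolution with $\mu$. The Fourier transform of $\mu'-\mu'*\vartheta_h$ vanishes for $|\theta|>N^{K+2}$. Elsewhere it is $O(N^{-L})$, by \eqref{eq:cf} and the choice of $\vartheta$. So this signed measure has density $O(N^{(K+2)m'-L})$. Its mass outside the ball of radius $2N$ is negligible, and hence its total variation is $O(N^{-K})$.

Put $e=N^{-K-1}(I,I)$. Up to negligible terms, $\mu'(\mathcal C+e)\leq\mu(\mathcal C)\leq\mu'(\mathcal C-e)$. Since $F$ has Lipschitz constant $O(N^{2\delta})$,
\[
\mu'(\mathcal C\pm e)\ \doteq\ \int F(z\mp e)\,\mu'(dz)\ \doteq\ \int F\,d\mu .\qedhere
\]
\end{proof}

\subsection{Dimension reduction}

\begin{lemma}\label{lem:gap}
If $Q\in\QQ(\delta)$, then $\P_Q(\|S_n\|\op-\|S_n^\circ\|\op\leq3\tau)\lesssim N^{-K}$.
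\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:exp} to $\chi(\|A\|_F^2/b^4)\,\chi((\nu(A)-\nu(A^\circ))/(4\tau))$. By \eqref{eq:exp} and \eqref{eq:local}, it suffices to show that
\begin{equation}\label{eq:gaussgap}
\P\big(\|G_Q\|\op-\|G_Q^\circ\|\op\leq9\tau\big)\lesssim N^{-K-1}.
\end{equation}
Put $\varrho=\tau^{1/4}$. Let $\Pi$ project onto the eigenvectors of $\Sigma$ with $\lambda_l\geq\varrho$, and let $\Pi^\perp=I-\Pi$. The rank of $\Pi$ lies between $d$ and $1/\varrho$. We need three facts about $G_Q$.

First, \eqref{eq:nd} shows that the first $m$ diagonal entries of $G_Q$ have covariance matrix at least $I/(2b)$. Hence $\P(\|G_Q\|\op\leq\varrho^{1/8})\lesssim(b^{1/2}\varrho^{1/8})^m\leq\varrho^{m/10}$.

Second, let $G^\perp=\Pi^\perp G_Q\Pi^\perp$. Then $\E(G^\perp)^2\preceq b\,\Pi^\perp\Sigma_Q\Pi^\perp$. Wick's formula and the inequality $\tr(ABAB)\leq\tr(A^2B^2)$ give
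\[
\E\tr (G^\perp)^4\ \leq\ 3\|\E(G^\perp)^2\|_F^2\ \leq\ 3b^2(\sqrt\varrho+N^{-\delta})^2\ \leq\ 12b^2\varrho .
\]
By Lemma~\ref{lem:tails}(b), the event $\|G^\perp\|\op>\varrho^{1/5}$ has negligible probability.

Third, let $\mathsf P$ be the projection $A\mapsto\Pi A\Pi$ on $\Sy$, and let $\mathsf N$ be the negative part of $\Gamma_Q-b^{-1}\varrho^2\mathsf P$. The rank of $\mathsf N$ is at most that of $\mathsf P$, and $\|\mathsf N\|\op\leq4N^{-\delta}$ by \eqref{eq:nd}. Thus $\tr(\mathsf N)\leq4\varrho^{-2}N^{-\delta}\leq4\tau^3$. Add to $G_Q$ an independent centered Gaussian element with covariance $\mathsf N$, and call the sum $G$. Then $\|G-G_Q\|_F>\tau/2$ has negligible probability. Furthermore, $G$ can be represented as
\[
G=G'+b^{-1/2}\varrho\,W,
\]
where $W$ is standard Gaussian on the range of $\mathsf P$, and is independent of $G'$.

So, apart from a probability $O(\varrho^{m/10})$, the event in \eqref{eq:gaussgap} implies
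\[
\|G\|\op-\|G^\circ\|\op\leq10\tau,\qquad \tfrac12\varrho^{1/8}\leq\|G\|\op\leq2b^2,\qquad\|\Pi^\perp G\Pi^\perp\|\op\leq2\varrho^{1/5}.
\]
Let $x\in\mathbb V^\perp$ be a unit eigenvector of $G^\circ$ whose eigenvalue has largest modulus, chosen as a measurable function of $G^\circ$. When the last display holds,
\[
\|G\|\op-10\tau\ \leq\ |\langle x,Gx\rangle|\ \leq\ 2\|G\|\op\|\Pi x\|+2\varrho^{1/5},
\]
so that $\|\Pi x\|\geq1/3$. At the same time,
\[
\|\Pi_mGx\|^2=\|Gx\|^2-\|G^\circ\|\op^2\leq40b^2\tau=40b^2\varrho^4 .
\]
Now condition on $G'$ and $W^\circ$, which determine $x$. The vector $\Pi_mWx$ is then Gaussian on $\mathbb V$ with covariance $\frac12\|\Pi x\|^2I$. Hence the last two conclusions hold together with probability $O((b^{3/2}\varrho)^m)$. Since $(b^{3/2}\varrho)^m\leq\varrho^{m/10}\leq N^{-K-1}$, we obtain \eqref{eq:gaussgap}.
\end{proof}

\subsection{The characteristic function of the Schur complements}

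\begin{lemma}\label{lem:cf}
If $Q\in\QQ(\delta)$ and $R$ is $\gamma$-smooth, then \eqref{eq:cf} holds.
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $C_1$.

\emph{Step 1: Differencing.} Write $\theta=(\theta_+,\theta_-)$. Choose a unit vector $a\in\mathbb V$, and then $k\in\{4K+8,4K+9\}$, such that
\begin{equation}\label{eq:parity}
|\langle a,\theta_+a\rangle|+|\langle a,\theta_-a\rangle|\gtrsim|\theta|,\qquad(-1)^k\langle a,\theta_+a\rangle\langle a,\theta_-a\rangle\geq0 .
\end{equation}
Put $\sigma=\delta/(4K+10)$, $s=\lceil n(N^\sigma/|\theta|)^{2/k}\rceil$ and $\alpha=\sqrt{s/n}$. The range of $|\theta|$ gives
\begin{equation}\label{eq:scales}
s\geq N^{1/2},\qquad\alpha\lesssim N^{-\sigma},\qquad|\theta|\alpha^k\asymp N^\sigma .
\end{equation}
Taking $C_1$ large makes $\gamma/\sigma$ as small as we need.

For $z=(A,Q')$, abbreviate $\psi(z)=\psi(A,R(Q'))$ and $\varphi(z)=\langle\theta/|\theta|,M(A,R(Q'))\rangle$. We multiply $M$ by a slightly wider cutoff of the same form as $\psi$. This leaves \eqref{eq:schur} valid on the open $\tau/10$-neighborhood $\Omega$ of $\supp\psi\subset\Sy\times\R$, and makes $\varphi$ a $C\gamma$-smooth function on all of $\Sy\times\PP$.

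Take disjoint blocks $I_1,\dots,I_k\subset\{1,\dots,n\}$ of size $s$. From now on, condition on the observations indexed by the remaining set $I_0$. All bounds will be uniform in these observations. Put
\[
z_*=(A_*,Q_*)=\Big(n^{-1/2}\sum_{i\in I_0}(Y_i-\Sigma_Q),\ \ Q+n^{-1}\sum_{i\in I_0}(\dirac_{X_i}-Q)\Big).
\]
Make two independent copies of each block, labeled $0$ and $1$. For copy $\omega$ of block $l$, let $Q_l^\omega$ be its empirical distribution, and put
\[
S_l^\omega=\sqrt s\,(\Sigma_{Q_l^\omega}-\Sigma_Q),\qquad\xi_l^\omega=\big(\alpha S_l^\omega,\ \alpha^2(Q_l^\omega-Q)\big),\qquad B_l=S_l^0-S_l^1.
\]
For $x\in[0,1]^k$, let $z_x=z_*+\sum_l((1-x_l)\xi_l^0+x_l\xi_l^1)$. At each vertex of the cube, this is a copy of $(S_n,Q_n)$. Applying the Cauchy--Schwarz inequality once in each block gives
\begin{equation}\label{eq:weyl}
\big|\E\,(\psi e^{\ii|\theta|\varphi})(S_n,Q_n)\big|^{2^k}\ \leq\ \E\Big[\prod_{x\in\{0,1\}^k}\psi(z_x)\,\exp\big(\ii|\theta|(-1)^{x_1+\dots+x_k}\varphi(z_x)\big)\Big].
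\end{equation}
The total phase on the right is $|\theta|\alpha^k\Theta(\alpha)$, where
\[
\Theta(\alpha)=\int_{[0,1]^k}D^k\varphi(z_x)\big[(B_1,\alpha(Q_1^0-Q_1^1)),\dots,(B_k,\alpha(Q_k^0-Q_k^1))\big]\,dx .
\]
Here $\Theta$ is viewed as a function of $\alpha$, with the $S_l^\omega$ and $Q_l^\omega$ held fixed. Define the $k$-linear form $\Lambda=|\theta|\alpha^kD_A^k\varphi(z_*)$ on $\Sy$. The right side of \eqref{eq:weyl} is then $\E[\mathcal A\mathcal E]$, where
\[
\mathcal E=e^{\ii\Lambda(B_1,\dots,B_k)},\qquad\mathcal A=\exp\Big(\ii|\theta|\alpha^{k+1}\int_0^1\Theta'(y\alpha)\,dy\Big)\prod_{x\in\{0,1\}^k}\psi(z_x).
\]
Let $\Xi=2+\max_{l,\omega}\|S_l^\omega\|_F$, so that $\|\Xi\|_{L^p}\leq c_pb$ for all $p$ by Lemma~\ref{lem:tails}(a). If $(A_*,R(Q_*))\notin\Omega$, then $\mathcal A=0$ unless $\alpha\Xi N^{2\gamma}\gtrsim\tau$, which has negligible probability. So we may assume that $(A_*,R(Q_*))\in\Omega$.

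\emph{Step 2: Separating $\mathcal A$ from $\mathcal E$.} Take Hoeffding decompositions with respect to the $s$ pairs of observations in the two copies of the last block, holding the other blocks fixed. With the notation of Lemma~\ref{lem:hoeffding} and $\ell=\lceil N^{\sigma/k}\rceil$, orthogonality and the bounds $|\mathcal A|,|\mathcal E|\leq1$ give
\begin{equation}\label{eq:split}
|\E[\mathcal A\mathcal E]|\leq\|\mathcal A_{\geq\ell}\|_{L^2}+\|\mathcal E_{<\ell}\|_{L^2}.
\end{equation}
By \eqref{eq:scales}, we have $|\theta|\alpha^{k+1}\lesssim1$. Thus, for $r\geq1$, the $r$th derivative of $\mathcal A$ with respect to $(S_k^0,Q_k^0,S_k^1,Q_k^1)$ is bounded by $c_r(N^\gamma\Xi)^{Cr}$. Replacing one pair of observations moves this argument by $O(b/\sqrt s)$. Hence $\|\nabla_V\mathcal A\|_{L^2}\leq c_rN^{C\gamma r}s^{-r/2}$ when $|V|=r$, and Lemma~\ref{lem:hoeffding} yields
\[
\|\mathcal A_{\geq\ell}\|_{L^2}^2\leq c_r(N^{C\gamma}/\ell)^r .
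\]
Since $r$ is arbitrary and $\gamma/\sigma$ is small, the first term in \eqref{eq:split} is negligible.

\emph{Step 3: Comparison with Gaussian blocks.} For $A\in\Sy$, put $p(A)=|\E_Q\exp(\ii\langle A,Y_1\rangle_F/\sqrt s)|^2$. The characteristic function of each $B_l$ is $p(A)^s\geq0$. If $A$ represents the linear form $\Lambda(B_1,\dots,B_{k-1},\cdot)$, then $\mathcal E$ is conditionally a product of $s$ independent factors with modulus $1$ and mean $p(A)$. So the conditional second moment of $\mathcal E_{<\ell}$ equals
\[
\P\big(\mathrm{Bin}(s,1-p(A)^2)<\ell\big)\ \leq\ \exp\Big(1-\frac{s(1-p(A))}{2\ell}\Big),
\]
where we used Chernoff's bound with parameter $1/\ell$. The right side also bounds $p(A)^s$. When $\|A\|_F\leq N^{\delta/2}$, the inequality $1-\cos y\geq y^2/3$ for $|y|\leq1$ and \eqref{eq:nd} give
\[
s(1-p(A))\ \geq\ \tfrac23\langle A,\Gamma_QA\rangle_F\ \geq\ \tfrac2{3b}\|\Pi_dA\Pi_d\|_F^2-3 .
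\]

Let $q$ be a fixed integer. For each $l\leq k$, let $E_{l1},\dots,E_{lq}$ be orthonormal elements of $\Pi_d\Sy\Pi_d$, to be chosen in Step 4. Define $W_l=(2/(3b\ell))^{1/2}\sum_{i\leq q}g_{li}E_{li}$, with independent standard normal $g_{li}$. We have shown that when $\|A\|_F\leq N^{\delta/2}$, both $p(A)^s$ and the binomial probability above are $\lesssim\E e^{\ii\langle A,W_l\rangle_F}$.

We first use this to bound $\|\mathcal E_{<\ell}\|_{L^2}^2$ in terms of $\E e^{\ii\Lambda(B_1,\dots,B_{k-1},W_k)}$. We then use it to replace $B_{k-1},\dots,B_1$ by $W_{k-1},\dots,W_1$, one at a time, conditioning on the other arguments of $\Lambda$. In each application, $\|A\|_F$ is at most $O(N^{\sigma+C\gamma})$ times the product of the norms of the other arguments. It therefore exceeds $N^{\delta/2}$ with negligible probability. Consequently, up to a negligible term,
\begin{equation}\label{eq:gausschaos}
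\|\mathcal E_{<\ell}\|_{L^2}^2\ \lesssim\ \E\,e^{\ii\Lambda(W_1,\dots,W_k)}.
\end{equation}

\emph{Step 4: Cycles that do not interact.} Put $U_\pm=\Pi_m\pm Z_\pm A\Pi_m$. Differentiation in $A$ gives
\[
DZ_\pm[B]=\pm Z_\pm BZ_\pm,\qquad DU_\pm[B]=\pm Z_\pm BU_\pm,\qquad DM_\pm[B]=\mp U_\pm^*BU_\pm.
\]
By induction, with a sum over the permutations $\pi$ of $\{1,\dots,k\}$,
\begin{equation}\label{eq:walks}
D_A^kM_\pm[B_1,\dots,B_k]=-(\pm1)^k\sum_\pi U_\pm^*B_{\pi(1)}Z_\pm B_{\pi(2)}\cdots Z_\pm B_{\pi(k)}U_\pm .
\end{equation}
We evaluate these operators at $(A,t)=(A_*,R(Q_*))$.

Successively choose unit vectors $v_{li}$, for $1\leq l<k$ and $i\leq q$, in the range of $\Pi_d$. Each is taken orthogonal to $\mathbb V$, to the ranges of $U_\pm$, and to $v$ and $Z_\pm v$ for every previously chosen $v$. This is possible if $d\geq3m+3kq$. Set $v_{0i}=v_{ki}=a$ and
\[
E_{li}=(v_{l-1,i}\otimes v_{li}+v_{li}\otimes v_{l-1,i})/\sqrt2 .
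\]
For each $l$, these are orthonormal. They may be viewed as the edges of $q$ cycles of length $k$ that meet only at $a$.

We have $U_\pm^*a=a$ and $Z_\pm a=0$. For distinct chosen vectors $v,v'$, we have $U_\pm^*v=0$ and $\langle v,Z_\pm v'\rangle=0$. So, when $B_l=E_{li_l}$ in \eqref{eq:walks}, a non-zero term corresponds to a walk from $a$ to $a$ that uses each of these $k$ edges once and avoids $a$ in between. Such a walk goes around a single cycle, in one of two directions. Hence $\Lambda(E_{1i_1},\dots,E_{ki_k})=0$ unless $i_1=\dots=i_k$, and
\[
\Lambda(E_{1i},\dots,E_{ki})=-2^{1-k/2}\alpha^k\sum_\pm(\pm1)^k\langle a,\theta_\pm a\rangle\prod_{l=1}^{k-1}\langle v_{li},Z_\pm v_{li}\rangle .
\]
Since $\|A^\circ\|\op<t$, each factor in the product is at least $1/(2t)\gtrsim N^{-\gamma}$. By \eqref{eq:parity}, the two terms do not cancel, and so $|\Lambda(E_{1i},\dots,E_{ki})|\gtrsim N^{\sigma-C\gamma}$.

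It follows that $\Lambda(W_1,\dots,W_k)=\sum_{i\leq q}y_i\,g_{1i}\cdots g_{ki}$, with $|y_i|\gtrsim N^{\sigma/3}$. For independent standard normal $g_l$,
\[
\E e^{\ii yg_1\cdots g_k}=\E e^{-y^2g_1^2\cdots g_{k-1}^2/2}\lesssim|y|^{-1/k},
\]
as is seen by separating the event that some $|g_l|\leq|y|^{-1/k}$. Thus the right side of \eqref{eq:gausschaos} is $O(N^{-\sigma q/(3k)})$. We take $q\geq6k2^kL/\sigma$, and combine this with \eqref{eq:weyl} and \eqref{eq:split}. Averaging over the observations in $I_0$ finishes the proof.
\end{proof}

\section{Bootstrap iteration}\label{sec:iter}

Let $\bar P$ be the distribution $P$ conditioned on $\{\|x\|^2\leq b\}$. All bounds in this section are uniform in $u$.

\begin{proposition}\label{prop:iter}
Let $0\leq i\leq J$, with $u\in\R$ if $i=0$ and $u\in[0,1]$ otherwise. For every $\eta$, there is an $\eta$-smooth function $g$ on $\PP\times[0,1/N]$ such that, for $N\leq n\leq N^2$ and $Q\in\QQ(\eta)$,
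\[
H_i(u,Q)=g(Q,1/n)+O(N^{-J}),\qquad H_i(u,P)=g(\bar P,1/n)+O(N^{-J}).
\]
If $i\geq1$, then $N^i(g(\cdot,1/n)-u)$ is also $\eta$-smooth.
\end{proposition}

We will use the variable $\e$ in place of $1/n$, and write levels near $u$ as $u+wv$, where $w=u\wedge(1-u)$. Define
\[
\DD(\eta)=\big\{(v,Q,\e):\ |v|\leq N^{-\eta},\ Q\in\QQ(\eta),\ 0\leq\e\leq1/N\big\}.
\]
An $\eta$-smooth function on $\DD(\eta)$ is \emph{extended} by multiplying it by $\chi(4N^{2\eta}v^2)\chi(4N^{2\eta}\|\int\Psi\,d(Q-P)\|^2)$. The result is $C\eta$-smooth on $\R\times\PP\times[0,1/N]$, and is unchanged on $\DD(2\eta)$.

\begin{proof}
Markov's inequality gives $\P(\|X_1\|^2>b)\leq N^{1-\sqrt d}$. By the Cauchy--Schwarz inequality, it follows that $\|\int\Psi\,d(\bar P-P)\|\leq N^{-K-2}$ when $d$ is large. For $n\leq N^2$, samples from $P$ and $\bar P$ can be coupled to coincide with probability $1-O(N^{-K})$. When they do, the two versions of $T_n$ differ by at most $N^{-K-1}$. Also, Proposition~\ref{prop:smooth} shows that shifting $R$ by $N^{-K-1}$ changes $\P_{\bar P}(T_n\leq R(Q_n))$ by $O(N^{-K})$. Thus, for the radii covered by that proposition,
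\begin{equation}\label{eq:trunc}
\P(T_n\leq R(P_n))\doteq\P_{\bar P}(T_n\leq R(Q_n)),
\end{equation}
however $R$ is defined outside of $\PP$.

It suffices to prove the result with $C\eta$ in place of $\eta$. For $i=0$, it follows from \eqref{eq:plan} and \eqref{eq:trunc} with the constant radius $u$. Suppose $i\geq1$ and $w\geq N^{-J}$. Take $g=u+wh_i(0,\cdot,\cdot)$, where $h_i$ is the extension of the function in Lemma~\ref{lem:iter} below. That lemma gives all the claims except the one about $H_i(u,P)$, which follows from \eqref{eq:trunc} and the inclusions \eqref{eq:sandwich}. Lastly, if $w<N^{-J}$, we take $g=u$, and use monotonicity in $u$ to compare with the level $N^{-J}$ or $1-N^{-J}$.
\end{proof}

\begin{lemma}\label{lem:iter}
Let $1\leq i\leq J$ and $w\geq N^{-J}$. For every $\eta$, there are $\eta$-smooth functions $R_i$ and $h_i$ on $\DD(\eta)$ such that the following hold on $\DD(2\eta)$, for all $n\geq N$.
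\begin{enumerate}[(a)]
\item $|\Phi_Q(t)-u|\leq w/2$ whenever $|t-R_i(v,Q,\e)|\leq N^{-\eta}$.
\item $\rho_i(R_i(v,Q,1/n),Q)\doteq u+wv$.
\item $H_i(u+wv,Q)\doteq\P_Q(T_n\leq R_i(v,Q_n,1/n))\doteq u+wh_i(v,Q,1/n)$.
\item The function $(v,Q)\mapsto N^i(h_i(v,Q,1/n)-v)$ is $\eta$-smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
In (c), the radius is undefined only with negligible probability. All the assertions persist when $\eta$ is increased. Each step below multiplies $\eta$ by a constant $C$, which is harmless because $\eta$ is arbitrary and the number of steps depends only on $j$. The induction carries along one more property:
\begin{enumerate}
\item[(e)] For each $(v,Q)$ and $n$, put $R=R_i(v,\cdot,1/n)$. There is an $\eta$-smooth $R'$ on $\QQ(\eta)$ such that $R'(Q)=R(Q)$, the function $N^{i-1}(R-R')$ is $\eta$-smooth, and $\P_Q(T_n\leq R'(Q_n))\doteq u+wv$.
\end{enumerate}

\emph{Step 1: Gaussian quantiles.} Let $q_Q=\inf\{t:\Phi_Q(t)\geq u\}$, so that $0\leq q_Q\leq b^2$. By Lemma~\ref{lem:tails}(c), $\Phi_Q$ is strictly increasing where it lies in $(0,1)$, and so $q_Q$ is continuous in $Q$. We claim that, for $Q\in\QQ(\eta)$,
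\begin{equation}\label{eq:quantile}
\Phi_Q(q_Q)\doteq u,\qquad\text{and}\qquad|\Phi_Q(t)-u|\leq w/2\ \text{ when }|t-q_Q|\leq2N^{-\eta}.
\end{equation}
Apply Proposition~\ref{prop:smooth} with $\gamma=\eta/C$, so that $\tilde\Phi(t)=\E f(G_Q,t)$ is $\eta/4$-smooth. Letting $n\to\infty$ with $N$ fixed gives $\Phi_Q\doteq\tilde\Phi$ on $\R$, by the central limit theorem in $\Sy$ and right continuity. So the jumps of $\Phi_Q$ are $O(N^{-K})$, which gives the first claim.

If $u\leq1/2$, then $|\tilde\Phi|\leq2w$ to the left of $q_Q$. Otherwise, $|1-\tilde\Phi|\leq2w$ to the right of $q_Q$. In both cases, Lemma~\ref{lem:interp} gives $|\tilde\Phi^{(r)}(q_Q)|\leq c_rwN^{\eta r/2}$ for $r\geq1$. A Taylor expansion of sufficiently high order at $q_Q$ now gives the second claim.

We also record how such a bound is used. For $f$ and $\tau$ as in Proposition~\ref{prop:smooth}, let $f_u=f-1\{u>1/2\}$. By part (a) of that proposition,
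\begin{equation}\label{eq:support}
\sup_{|t-t_0|\leq4\tau}|\Phi_Q(t)-u|\leq w/2\quad\Longrightarrow\quad\P\big((G_Q,t_0)\in\supp f_u\big)\leq2w .
\end{equation}
Since $f-u=f_u\pm w$, this lets us divide by $w$ in \eqref{eq:local}.

\emph{Step 2: Construction of $R_1$.} Take $f$ from Proposition~\ref{prop:smooth} with $\gamma=2\eta$, and put
\[
F(t,Q,\e)=\sum_{l=0}^K\e^l\,\LL_l[f(\cdot,t)](Q).
\]
For $Q\in\QQ(C\eta)$, we have $\rho_1(t,Q)\doteq F(t,Q,1/n)$ and $\Phi_Q(t)\doteq F(t,Q,0)$. Consider the region $|t-q_Q|\leq N^{-\eta}$. By \eqref{eq:quantile}, \eqref{eq:support} and \eqref{eq:local}, the function $(F-u)/w$ satisfies the bounds for $C\eta$-smoothness there.

With $x=N^{-K/2}$, Lemma~\ref{lem:tails}(c) gives $\Phi_Q(t+x)-\Phi_Q(t)\gtrsim wx/b$ in this region. Since $w\geq N^{-K/4}$, Taylor's formula gives $\partial_tF(t,Q,0)\gtrsim w/b$. Smoothness in $\e$ then shows that, for all $\e\leq1/N$,
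\[
\partial_tF(t,Q,\e)\gtrsim w/b,\qquad F(q_Q,Q,\e)=u+O(wN^{-1+C\eta}).
\]
So, on $\DD(C\eta)$, the equation $F(t,Q,\e)=u+wv$ has a unique solution $t=R_1(v,Q,\e)$ in the region, and this solution is $C\eta$-smooth. Properties (a) and (b) follow. Property (e) holds with the constant $R'=R_1(v,Q,1/n)$, because $\P_Q(T_n\leq R')=\rho_1(R',Q)$.

\emph{Step 3: Properties (a), (b) and (e) imply (c) and (d).} Extend $R_i$ and $R'$ with the same cutoff, and take $\gamma=C\eta$ large enough that the extensions are $\gamma$-smooth and $4\tau\leq N^{-\eta}$. With the corresponding $f$, define $h_i$ by
\[
u+wh_i(v,Q,\e)=\sum_{l=0}^K\e^l\,\LL_lf^{R_i(v,\cdot,\e)}(Q).
\]
By (a), \eqref{eq:support} and \eqref{eq:local}, this function is $C\eta$-smooth on $\DD(C\eta)$. The second relation in (c) is \eqref{eq:plan}.

Next, take $R$ and $R'$ as in (e). Applying \eqref{eq:plan} to $R'$ gives
\[
w\big(h_i(v,Q,1/n)-v\big)\ \doteq\ \sum_{l=0}^Kn^{-l}\LL_l[f^R-f^{R'}](Q).
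\]
The term $l=0$ vanishes, because $R(Q)=R'(Q)$. Also, the function
\[
N^{i-1}(f^R-f^{R'})=N^{i-1}(R-R')\int_0^1\partial_tf\big(\cdot\,,R'+y(R-R')\big)\,dy
\]
is $C\eta$-smooth. So \eqref{eq:local} and \eqref{eq:support} bound the other terms by $O(wN^{-i+C\eta})$. Hence $|h_i(v,Q,1/n)-v|\lesssim N^{-i+C\eta}$ on $\DD(C\eta)$.

To obtain the same bound for derivatives, restrict this function to the points
\[
\Big(v+s_0,\ \ Q+\sum_{a=1}^rs_a(\dirac_{x_a}-Q)\Big),
\]
where $\|x_a\|^2\leq b$ and $(s_0,\dots,s_r)$ ranges over the cube in Lemma~\ref{lem:interp}. These points stay in the domain if $(v,Q)$ is taken from the domain with twice the exponent. That lemma then bounds the kernels of all derivatives, which proves (d).

In particular, $|\partial_vh_i(v,Q,1/n)|\leq2$. Put $v_\pm=v\pm cN^{-K}/w$ for a large constant $c$. By (b) and the monotonicity of $\rho_i$, when $Q_n\in\QQ(2\eta)$ we have
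\begin{equation}\label{eq:sandwich}
\{t\leq R_i(v_-,Q_n,1/n)\}\ \subset\ \{t:\rho_i(t,Q_n)\leq u+wv\}\ \subset\ \{t\leq R_i(v_+,Q_n,1/n)\}.
\end{equation}
The statistic $T_n$ lies in each of the outer sets with probability $u+wh_i(v,Q,1/n)+O(N^{-K})$. This completes the proof of (c).

\emph{Step 4: Construction of $R_{i+1}$.} By (d) and smoothness in $\e$, both $h_i-v$ and $\partial_vh_i-1$ are $O(N^{-1+C\eta})$ for all $\e\leq1/N$. So $h_i$ has a $C\eta$-smooth inverse $h_i^{-1}$ in the variable $v$, defined on $\DD(3\eta)$. Since $h_i^{-1}-\mathrm{id}=-(h_i-\mathrm{id})\circ h_i^{-1}$, the inverse also satisfies (d), with exponent $C\eta$. Define
\[
R_{i+1}(v,Q,\e)=R_i\big(h_i^{-1}(v,Q,\e),Q,\e\big).
\]
Property (a) is inherited from $R_i$. Put $v'=h_i^{-1}(v,Q,1/n)$. By \eqref{eq:prepivot}, (b) and (c),
\[
\rho_{i+1}(R_{i+1}(v,Q,1/n),Q)=H_i\big(u+wv'+O(N^{-K}),Q\big)\doteq u+wh_i(v',Q,1/n)=u+wv,
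\]
which is (b) for $i+1$. For (e), take $R'=R_i(v',\cdot,1/n)$, with $v'$ held fixed. It agrees with $R=R_{i+1}(v,\cdot,1/n)$ at $Q$, and it has the required coverage by (c). Lastly, $R(Q')-R'(Q')$ is the product of $h_i^{-1}(v,Q',1/n)-v'$ and an average of $\partial_vR_i$. Hence $N^i(R-R')$ is $C\eta$-smooth, which closes the induction.
\end{proof}

\section{Completing the proof of Theorem~\ref{thm}}\label{sec:final}

Fix a small $\eta$ depending only on $j$. This determines $d$ and $c_0$, and so all implicit constants now depend only on $j$. A $C\eta$-smooth function of $\e\in[0,1/N]$ is within $O(N^{-J+1/2})$ of its Taylor polynomial of degree $J-1$. Therefore, Proposition~\ref{prop:iter} shows that Lemma~\ref{lem:extrap} applies to each sequence $n\mapsto H_i(u,P)$, uniformly in $u$.

\medskip\noindent\textbf{Parts (ii) and (iii).} For $i=0$, Lemma~\ref{lem:extrap} gives (iii) with a leading term $a_0(t)$ that is the uniform limit of $\P(T_n\leq t)$. This limit is $\Phi_P(t)$, by the central limit theorem and right continuity.

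Next, $\P(\Sigma\in\mathcal B_j(u))=H_{j+1}(u,P)$. Proposition~\ref{prop:iter} with $N=n$ gives $H_{j+1}(u,P)-u=O(n^{-j-1+\eta})=o(n^{-j})$ as $n\to\infty$. The last assertion of Lemma~\ref{lem:extrap} now gives (ii).

\medskip\noindent\textbf{Part (i).} Fix $u$, and put $\Delta_n=H_j(u,P_n)-H_j(u,P)$. (This is zero if $j\geq1$ and $u\notin[0,1]$.) Take $g$ from Proposition~\ref{prop:iter} with $i=j$, and let $\bar g(Q,\e)=g(Q,\e)-g(\bar P,\e)$. Under the coupling used for \eqref{eq:trunc}, we have
\begin{equation}\label{eq:Delta}
\Delta_n=\bar g(Q_n,1/n)+O(N^{-J})\quad\text{with probability }1-O(N^{-K}),
\end{equation}
where $Q_n$ comes from a sample of $\bar P$ and $N\leq n\leq N^2$. Thus, by Proposition~\ref{prop:exp},
\[
\E\Delta_n^2=\sum_{l=1}^Kn^{-l}\LL_l[\bar g^2](\bar P,1/n)+O(N^{-J}).
\]
The term $l=0$ is absent because $\bar g(\bar P,\e)=0$. The sum is a $C\eta$-smooth function of $1/n$, so Lemma~\ref{lem:extrap} applies to $\E\Delta_n^2$. Since $N^j\bar g(\cdot,1/n)$ is $\eta$-smooth, taking $N=n$ shows that $\E\Delta_n^2=O(n^{-2j-1+C\eta})=o(n^{-2j})$. As $2j+1<J$, the lemma improves this to
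\begin{equation}\label{eq:variance}
\E\Delta_n^2\lesssim(N_0/n)^{2j+1}.
\end{equation}

We may assume that $n\geq N_0$, since (i) is trivial otherwise. Take $N=n$, and consider the Hoeffding decomposition
\[
F:=n^j\bar g(Q_n,1/n)=\E F+\sum_{a=1}^nF_{\{a\}}+F_{\geq2}.
\]
By \eqref{eq:Delta} and \eqref{eq:variance}, we have $\E F^2\lesssim N_0^{2j+1}/n$. This bounds both $(\E F)^2$ and the variance of the linear part. Smoothness gives $|F_{\{a\}}|\lesssim n^{-1+2\eta}$, and by Lemma~\ref{lem:hoeffding} it also gives $\|F_{\geq2}\|_{L^p}\leq c_pn^{-1+3\eta}$ for all $p\geq2$. We apply Bernstein's inequality to the linear part and Markov's inequality to $F_{\geq2}$. It follows that, with probability $1-O(n^{-K})$,
\[
|\Delta_n|\lesssim\sqrt{\log n}\,(N_0/n)^{j+1/2}.
\]
By Fatou's lemma, the same is true of the left limit at $u$. Take a union bound over the quantiles of $H_j(\cdot,P)$ at the levels in $(0,1)$ that are multiples of $n^{-j-1}$, together with their left limits. Monotonicity extends the bound to all $u$, at an added cost of $n^{-j-1}$. The exceptional probability is $O(n^{j+1-K})=O(1/n)$, which proves (i).\qed

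\section{Background results}

The first lemma collects known inequalities. Part (a) is from \cite[Theorem 3.5]{Pinelis}. Parts (b) and (c) are consequences of Gaussian isoperimetry \cite[Chapters 1 and 3]{LT}, where for (c) we note that $\|\Gamma_Q\|\op\leq b^2$.

\begin{lemma}\label{lem:tails}
\begin{enumerate}[(a)]
\item If $\xi_1,\dots,\xi_n$ are independent centered elements of a separable Hilbert space with $\|\xi_i\|\leq B$, then $\P(\|n^{-1/2}\sum_i\xi_i\|\geq x)\leq2e^{-x^2/(2B^2)}$ for $x>0$.
\item If $G$ is a centered Gaussian element and $\|\cdot\|$ is a continuous seminorm, then $\P(\|G\|>x\,\E\|G\|)\leq2e^{-cx^2}$ for $x>0$, with an absolute constant $c>0$.
\item If $Q\in\PP$, $x\geq0$ and $\Phi$ is the standard normal distribution function, then $\Phi_Q(t+x)\geq\Phi(\Phi^{-1}(\Phi_Q(t))+x/b)$.
\end{enumerate}
\end{lemma}

For a bounded function $F$ of independent variables $\xi_1,\dots,\xi_n$, let $F=\sum_UF_U$ be its orthogonal Hoeffding decomposition, indexed by $U\subset\{1,\dots,n\}$. Put $F_{\geq\ell}=\sum_{|U|\geq\ell}F_U$ and $F_{<\ell}=F-F_{\geq\ell}$. Let $\nabla_V=\prod_{a\in V}(I-\E_a)$, where $\E_a$ integrates out $\xi_a$.

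\begin{lemma}\label{lem:hoeffding}
For $1\leq r\leq\ell$ and $p\geq2$,
\[
\binom\ell r\|F_{\geq\ell}\|_{L^2}^2\leq\sum_{|V|=r}\|\nabla_VF\|_{L^2}^2,\qquad\|F_{\geq2}\|_{L^p}\leq c_p\,n\max_{|V|=2}\|\nabla_VF\|_{L^\infty}.
\]
\end{lemma}
\begin{proof}
The first bound follows from $\nabla_VF=\sum_{U\supset V}F_U$. For the second, group the sets $U$ by their two largest elements to get $F_{\geq2}=\sum_{a<a'}\E(\nabla_{\{a,a'\}}F\,|\,\xi_1,\dots,\xi_a,\xi_{a'})$. Then apply Burkholder's inequality in $a'$ and in $a$.
\end{proof}

\begin{lemma}\label{lem:softmax}
Let $\tau=N^{-\gamma}$. There is an even $C\gamma$-smooth function $\nu$ on $\{\|A\|_F\leq3b^2\}$ with $|\nu(A)-\|A\|\op|\leq\tau/20$.
\end{lemma}
\begin{proof}
Let $\mathcal Z(A)=1+\sum_{p\geq1}\tr(A^{2p})/(2p)!$, so that $\mathcal Z(A)\geq\frac12e^{\|A\|\op}$. Differentiate term by term. In each trace, bound two factors in the Frobenius norm and the rest in the operator norm. This gives $\|D^r\mathcal Z(A)\|\leq(1+\|A\|_F)^2e^{1+\|A\|\op}$ for all $r\geq0$. Hence $\|D^r\log\mathcal Z(A)\|\leq c_r(1+\|A\|_F)^{2r}$ for $r\geq1$. The function $\nu(A)=\tau^2\log\mathcal Z(A/\tau^2)$ has the required smoothness, and its error is $O(\tau^2\log N)$.
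\end{proof}

The next result is a form of the Landau--Kolmogorov inequality.

\begin{lemma}\label{lem:interp}
Let $g$ be $\eta$-smooth on the cube $[0,N^{-2\eta}]^p$, with $|g|\leq w$ for some $w\geq N^{-K}$. Then $\|D^rg(0)\|\leq c_{r,p}\,wN^{2\eta r}$ for all $r$.
\end{lemma}
\begin{proof}
The Taylor polynomial of degree $L-1$ at $0$ has error $O(N^{-\eta(L-1)})$ on the cube. For a large fixed $L>r$, this polynomial is therefore $O(w)$ there. Rescale to the unit cube, and use the equivalence of norms on polynomials of bounded degree.
\end{proof}

\begin{lemma}\label{lem:extrap}
Let $|x_n|\leq1$. Suppose that for every $N\geq N_0$, there is a polynomial $p_N$ of degree less than $J$ with $|x_n-p_N(1/n)|\lesssim N^{-J+1/2}$ for $N\leq n\leq N^2$. Then there are numbers $a_l$, with $|a_l|\lesssim N_0^l$, such that
\[
\Big|x_n-\sum_{l<i}a_ln^{-l}\Big|\lesssim(N_0/n)^i\qquad\text{for all }n\geq1\text{ and }i<J.
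\]
In particular, if $i<J$ and $x_n=o(n^{-i+1})$ as $n\to\infty$, then $|x_n|\lesssim(N_0/n)^i$.
\end{lemma}
\begin{proof}
Let $a_l(N)$ be the coefficients of $p_N$. Interpolation at the $J$ points $n=2N,\dots,(J+1)N$ gives $|a_l(N)|\lesssim N^l$ and $|a_l(N)-a_l(2N)|\lesssim N^{l-J+1/2}$. Along $N=N_0,2N_0,4N_0,\dots$, the coefficients therefore converge to limits $a_l$, with $|a_l|\lesssim N_0^l$ and $|a_l-a_l(N)|\lesssim N^{l-J+1/2}$. For $n\geq N_0$, choosing such an $N$ with $N\leq n<2N$ gives $x_n=\sum_{l<J}a_ln^{-l}+O(n^{-J+1/2})$. This implies the stated bound, which is trivial for $n<N_0$. Finally, $x_n=o(n^{-i+1})$ forces $a_0=\dots=a_{i-1}=0$.
\end{proof}

\end{document}
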